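\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Hb{\mathbb{H}}
\def\Tb{\mathbb{T}}
\def\Gc{\mathcal{G}}
\def\Hc{\mathcal{H}}
\def\Lc{\mathcal{L}}
\def\la{\lambda}
\def\ta{\theta}
\def\om{\omega}
\def\ga{\gamma}
\def\de{\delta}
\def\ze{\zeta}
\def\sm{\setminus}
\def\le{\leqslant}
\def\ge{\geqslant}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Crit}{Crit}

\begin{document}

\title[A power saving in the Yoccoz inequality]{Connectors, rotation numbers and a power saving in the Pommerenke--Levin--Yoccoz inequality}
\author{Claude}
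\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a degree $d$ polynomial with connected Julia set, and let $\la$ be the multiplier of a repelling fixed point of combinatorial rotation number $p/q$. By the Pommerenke--Levin--Yoccoz inequality, a logarithm of $\la$ lies within $O(1/q)$ of $2\pi i p/q$. We improve this to $O(q^{-11/10}\log^4 q)$, with a constant depending only on $d$. The same bound follows for the diameter of every $p/q$-limb of the Mandelbrot set. Thus the classical order $1/q$ is not attained along any sequence of rotation numbers with $q\to\infty$. We do not reach the order $1/q^2$ conjectured by Milnor. The proof adapts the connector estimates of Blokh, Oversteegen and Timorin to finite invariant gaps.
\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}
Let $f$ be a polynomial of degree $d\ge 2$ with connected filled Julia set $K$. A repelling fixed point of $f$ carries an analytic invariant, its multiplier $\la$, and a combinatorial one, the rotation number $p/q$ of the external rays landing there. Our objective is to estimate how closely the second determines the first.

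The classical answer is due to Pommerenke \cite{Pom86}, Levin \cite{Lev91} and Yoccoz (see \cite{Hub93,Pet93}). For a suitable logarithm $L$ of $\la$, it gives
\begin{equation}\label{e:PLY}
\left|L-2\pi i\frac pq\right|\le \frac{2\log d}{q}.
\end{equation}
Consequently, the $p/q$-limb $\Lc_{p/q}$ of the Mandelbrot set has diameter $O(1/q)$. Milnor \cite{Mil92} conjectured that the true bound is $O(1/q^2)$.

The closest earlier result is that of Kapiamba \cite{Kap21}. Using parabolic implosion, he proved that $\diam\Lc_{p/q}$ is comparable to $1/q^2$ when the modified continued fraction of $p/q$ has a given length, with constants depending on this length. Levin \cite{Lev09} obtained bounds on limbs that take into account the period of the hyperbolic component. Near Siegel parameters of periodic type, renormalization gives the scaling of the centers of satellite components \cite{DLS20} and controls certain satellite copies \cite{DL23}. None of these results lowers the order $1/q$ for all rotation numbers at once. To our knowledge, it has been open even whether $q\diam\Lc_{p/q}\to 0$ as $q\to\infty$. We answer this question, with a power saving and in every degree.

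\subsection{Bounds on the multiplier}
Finitely many external rays, and at least one, land at a repelling fixed point of $f$. The map $f$ permutes them preserving their cyclic order, so it acts on them as a rotation by a reduced fraction $p/q$. This fraction is the \emph{combinatorial rotation number} of the fixed point.

\begin{thm}\label{t:main}
For every $d\ge 2$ there is a constant $C_d$ with the following property. Let $f$ be a degree $d$ polynomial with connected Julia set. If a repelling fixed point of $f$ has multiplier $\la$ and combinatorial rotation number $p/q$, where $q\ge 2$, then some logarithm $L$ of $\la$ satisfies
$$
\left|L-2\pi i\frac pq\right|\le C_d\,\frac{(\log q)^4}{q^{11/10}}.
$$
\end{thm}

No assumption is made on the arithmetic of $p/q$, and none on the critical orbits beyond their boundedness.

\subsection{Limbs of the Mandelbrot set}
Apart from its root on the main cardioid, $\Lc_{p/q}$ consists of the parameters $\mu$ for which $z^2+\mu$ has connected Julia set and a repelling fixed point of rotation number $p/q$.

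\begin{thm}\label{t:limb}
There is an absolute constant $C$ such that
$$
\diam\Lc_{p/q}\le C\,\frac{(\log q)^4}{q^{11/10}}
$$
for all reduced fractions $p/q\in(0;1)$. In particular, the sum of $(\diam\Lc_{p/q})^t$ over all limbs converges for $t>20/11$.
\end{thm}

Theorem \ref{t:limb} falls short of Milnor's conjecture, which asks for the exponent $2$ in place of $11/10$.

\subsection{Connectors and area}
Our starting point is an idea of Blokh, Oversteegen and Timorin \cite{BOT26}. They consider the invariant gap formed by the arguments of rays to an invariant continuum, on which a polynomial has degree $d_*>1$. At each dynamical level they cover these arguments by arcs called \emph{connectors}, and bound the number and the total length of the arcs. They then make a length--area estimate that involves only the rectangles over the connectors, rescaled level by level.

We follow this scheme for the finite gap formed by a cycle of rays landing at a fixed point. This corresponds to $d_*=1$, a case outside the scope of \cite{BOT26}, so we prove the estimates that we need. At potential $d^{-n}$ there are at most $dn$ connectors, and their total length is at most $2d^{-n}$. Hence all rays through one connector are a bounded hyperbolic distance apart at that potential.

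Inequality \eqref{e:PLY} compares the length of a ray in the quotient torus of the fixed point with the area of $q$ boxes placed along it. Since connectors are few and short, the forward orbits of these boxes must merge. A typical merger gives a local conformal map of the torus with derivative of order one. This map carries the boxes on neighboring strands of the ray to new places. The new copies also take up area, which the classical argument does not count.

\subsection{Organization of the paper}
Section \ref{s:gap} describes the torus, the connectors and the boxes. In Section \ref{s:merge}, we select a family of boxes of comparable size, arrange them in merging pairs, and find pairwise disjoint subsets of the torus that will receive the new copies. Section \ref{s:geom} shows that a definite proportion of the pairs admit inverse branches on large disks, and derives both theorems by comparing areas.

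\section{Rotational gap}
\label{s:gap}
After an affine conjugacy, $f$ is monic and the fixed point is $0$. Let $g$ be the Green function of $K$, let $\Phi:\{|w|>1\}\to\C\sm K$ be the inverse B\"ottcher map, and let $\Crit\subset K$ be the set of critical points. Write $D(z,r)$ for the open disk of radius $r$ about $z$.

The continuum $\{g\le t\}$ has capacity $e^t$ and contains $0$, so it lies in $\{|z|\le 4e^t\}$. It follows that the coefficients of $f$ are bounded in terms of $d$, and that all iterated preimages of $D(0,5)$ lie in a disk depending only on $d$. The letters $C$ and $c$ denote positive constants that depend only on $d$ and may change from line to line. The notation $X\asymp Y$ means $cY\le X\le CY$. By \eqref{e:PLY}, we may and do assume that $q$ is large in terms of $d$.

\subsection{The torus}
Let $\psi$ be the entire function with $\psi(0)=0$, $\psi'(0)=1$ and $\psi(\la w)=f(\psi(w))$. Set $\Psi(\ze)=\psi(e^\ze)$ and $a=\log|\la|$. For any logarithm $L$ of $\la$, we have $\Psi(\ze+L)=f(\Psi(\ze))$. The lattice $\Lambda=2\pi i\Z+L\Z$ defines a flat torus $\Tb=\C/\Lambda$ of area $2\pi a$. Let $\Hb$ be the right half-plane.

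The following description underlies the standard proofs of the landing theorem and of \eqref{e:PLY}; see \cite{EL89,Hub93,Pet93} and \cite[\S 18]{Mil06}.

\begin{prop}\label{p:tract}
Let $U$ be a component of $\Psi^{-1}(\C\sm K)$. There are a conformal isomorphism $h:\Hb\to U$, an argument $\ta$ of a ray landing at $0$, and a logarithm $L$ of $\la$ such that
$$
\Psi(h(u))=\Phi(e^{u+2\pi i\ta}),\qquad h(d^qu)=h(u)+v,\qquad v:=qL-2\pi ip.
$$
Moreover, $U+\eta$ is disjoint from $U$ for all $\eta\in\Lambda\sm\Z v$.
\end{prop}

Thus $h$ embeds the annulus $\Hb/(u\sim d^qu)$ in $\Tb$. By the Cauchy estimate, $|\psi(w)|\ge e^4>4e^2$ for some $w$ with $|w|=e^4$. Hence there is a point $\ze_*$ with $\re\ze_*=4$ and $g(\Psi(\ze_*))>2$. We fix the component $U$ containing $\ze_*$, together with $h$, $\ta$, $L$ and $v$. For $k\in\Z$, set
$$
\ga_k=h(d^{-k}),\qquad s_k=d^{-k}|h'(d^{-k})|.
$$
Then $\ga_{k+q}=\ga_k-v$ and $s_{k+q}=s_k$.

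\begin{lem}\label{l:LA}
We have $|\ga_{k+1}-\ga_k|\le Cs_k$, and
$$
\sum_{k=0}^{q-1}s_k^2\le Ca,\qquad qa\le |v|\le C\sum_{k=0}^{q-1}s_k\le C\sqrt{qa}\le C.
$$
\end{lem}

\begin{proof}
The first claim follows from the Koebe distortion theorem. The disks $d^{-k}D(1,\frac14)$ are pairwise disjoint, and the $h$-image of each contains $D(\ga_k,s_k/16)$. Comparing areas in $\Tb$ gives $\sum s_k^2\le Ca$. Now use $\re v=qa$ and the Cauchy--Schwarz inequality. The last bound follows from $qa\le C\sqrt{qa}$.
\end{proof}

We have to prove that $|v|\le Cq^{-1/10}\log^4q$. From now on we therefore assume that $|v|\ge q^{-1/10}$. Lemma \ref{l:LA} then gives
\begin{equation}\label{e:a}
cq^{-6/5}\le a\le Cq^{-1},\qquad W:=\frac{|v|^2}{a}\ge q|v|\ge q^{9/10}.
\end{equation}

\subsection{Holes and connectors}
Set $\ta_j=d^j\ta\in\R/\Z$, with indices taken modulo $q$, and let $\Theta$ be the set of these $q$ angles. The components of $(\R/\Z)\sm\Theta$ are called \emph{holes}; for their basic properties compare \cite{Gol92}. The \emph{successor} of a hole $(\ta_i;\ta_j)$ is the hole $(\ta_{i+1};\ta_{j+1})$. Taking successors permutes all $q$ holes in one cycle.

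A hole is \emph{major} if its length is at least $1/d$. The successor of any other hole is exactly $d$ times longer. Hence there is at least one major hole, and there are at most $d$. The \emph{depth} of a hole is the least number of steps that takes it to a major hole. It lies between $0$ and $q-1$.

\begin{dfn}[Connectors and classes]
For $n\ge 1$, remove all holes of depth less than $n$ from the circle. The remaining components, which may be points, are the \emph{level $n$ connectors}. For $k,l\in\Z/q\Z$, write $k\sim_n l$ if $\ta_{k-n}$ and $\ta_{l-n}$ lie in the same level $n$ connector. The equivalence class of $k$ is denoted by $[k]_n$ and called a \emph{level $n$ class}. Say that $k$ and $l$ \emph{merge at level $n$} if $k\sim_nl$ but $k\not\sim_{n+1}l$.
\end{dfn}

\begin{lem}\label{l:conn}
Let $n\ge 1$.
\begin{enumerate}
\item There are at most $dn$ level $n$ connectors. Their total length is at most $2d^{-n}$, and distinct ones are at least $d^{-n}$ apart.
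\item Every level $n$ class is a union of at most $d+1$ level $n+1$ classes. Classes of level $q$ are singletons.
\item Suppose that $k$ and $l$ merge at level $n$, and that the positively oriented arc $[\ta_{k-n};\ta_{l-n}]$ lies in a level $n$ connector. Then $[\ta_{k-n-1};\ta_{l-n-1}]$ contains a major hole. Each endpoint of the latter arc lies in a level $n+1$ connector adjacent to a major hole.
\end{enumerate}
\end{lem}

\begin{proof}
Distinct holes of depth $j$ are taken in $j$ steps to distinct major holes. Hence there are at most $d$ of them, each has length at least $d^{-j-1}$, and their total length is at most $d^{-j}$. This proves (1).

Successors of holes of depth at least $n+1$ have depth at least $n$, so $k\sim_{n+1}l$ implies $k\sim_nl$. The total number of classes grows by at most $d$ from one level to the next, and all depths are less than $q$. This proves (2).

In (3), the successors of the holes in $[\ta_{k-n-1};\ta_{l-n-1}]$ have depth at least $n$. These holes therefore have depth $0$ or at least $n+1$. Depth $0$ occurs because $k\not\sim_{n+1}l$. The first and the last major hole in the arc are adjacent to the two connectors in question.
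\end{proof}

\subsection{Boxes}
We also regard $\Psi$ as a function on the cylinder $\C/2\pi i\Z$. In this cylinder, the point and the set
$$
\ze(k,n)=\ga_k+(k-n)L,\qquad \beta(k,n)=h\bigl(d^{-k}D(1,\tfrac14)\bigr)+(k-n)L
$$
depend only on $n\in\Z$ and on $k$ modulo $q$. We call $(k,n)$ an \emph{address}. For $n\ge 0$, define the \emph{box} $B(k,n)=\Psi(\beta(k,n))$, its \emph{center} $z(k,n)=\Psi(\ze(k,n))$, and its \emph{size}
$$
b(k,n)=s_k|\Psi'(\ze(k,n))|.
$$
Choosing a representative $k\ge n$, we see that
$$
B(k,n)=\Phi\circ\exp\bigl(d^{-n}D(1,\tfrac14)+2\pi i\ta_{k-n}\bigr).
$$
The map $f$ takes $B(k,n+1)$ conformally onto $B(k,n)$, center to center, and $b(k,n)=|f'(z(k,n+1))|\,b(k,n+1)$. By the Koebe theorems,
\begin{gather*}
D(\ze(k,n),s_k/16)\subset\beta(k,n)\subset D(\ze(k,n),s_k/2),\\
D\bigl(z(k,n),b(k,n)/16\bigr)\subset B(k,n)\subset\C\sm K.
\end{gather*}

\begin{lem}\label{l:box}
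Let $n,n'\ge 1$. The boxes $B(k,n)$ and $B(l,n')$ are disjoint unless $n=n'$ and $k\sim_nl$. If $k\sim_n l$, then $b(k,n)\asymp b(l,n)$, and the equipotential arc joining the two centers over their connector has length at most $Cb(k,n)$.
\end{lem}

\begin{proof}
On $B(k,n)$ we have $\frac34d^{-n}<g<\frac54d^{-n}$, so boxes of different levels are disjoint. Boxes over different connectors are disjoint by Lemma \ref{l:conn}(1). By the same lemma, the equipotential arc lifts under $\Phi\circ\exp$ to a segment of length at most $4\pi d^{-n}$ on the line $\re u=d^{-n}$. The map $\Phi\circ\exp$ is univalent on the disk of radius $d^{-n}$ about each point of this segment, so the Koebe distortion theorem applies.
\end{proof}

We will follow boxes backward until they are deep in the linearization domain. The next lemma bounds the time this takes. Set
$$
m=\lceil 2a^{-1}\log q\rceil.
$$

\begin{lem}\label{l:m}
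For every $k$, the map $\Psi$ is univalent on $D(\ze(k,m),1)$, and $|\Psi'(\ze(k,m))|\ge q^{-4}$.
\end{lem}

\begin{proof}
We first show that $\re\ze(k,0)\le C$. Put $F(u)=\re h(u)-a\log_d\re u$, so that $F(d^{-k})=\re\ze(k,0)$. Write $h^{-1}(\ze_*)=x+iy$. Then $x>2$ and $F(x+iy)\le 4$. Let $\nu\ge 0$ be the least integer with $d^\nu x\ge|y|$, and set $u_j=d^jx+iy$ for $0\le j\le\nu$. The disks $D(u_j,d^jx/4)$ are pairwise disjoint, and $|u|$ varies by a bounded factor on their union. Hence their $h$-images have disjoint embedded projections to $\Tb$. As in Lemma \ref{l:LA}, we obtain $|h(u_\nu)-h(u_0)|\le C\sqrt{\nu a}$, and so
$$
F(u_\nu)\le 4+C\sqrt{\nu a}-\nu a\le C.
$$
The point $u_\nu$ is at a bounded hyperbolic distance from some $d^{-k}$. Therefore $\re\ze(k,0)\le C$ for one value of $k$. The total variation of $\re\ze(k,0)$ over a period is at most $C\sum s_k+qa\le C$, so the bound holds for all $k$.

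Near $0$ we have $|f(z)-\la z|\le C|z|^2$, and $|\la|\ge 1+a$. Hence the local inverse of $f$ maps a disk $D_0=D(0,ca)$ univalently into a compact subset of $D_0$. The Koenigs coordinate is then univalent on $D_0$, and $\psi$ maps $D(0,ca/4)$ univalently into $D_0$. The bounds $|f(z)|\le C|z|$ and $g\le C$ on the unit disk show that $g(z)\to 0$ as $z\to 0$, uniformly in $f$. Since $g(z(k,0))=1$ and $q$ is large, $z(k,0)\notin D_0$. Thus $\exp\re\ze(k,0)\ge ca/4$.

It follows that $caq^{-2}\le\exp\re\ze(k,m)\le Cq^{-2}$. By \eqref{e:a}, the upper bound is much smaller than $a$. Both claims now follow from the univalence of $\psi$ on $D(0,ca/4)$.
\end{proof}

\section{Merging of boxes}
\label{s:merge}
In this section, we extract a family of boxes that accounts for the displacement $v$ up to a logarithmic factor. We then study how their orbits merge.

\subsection{Boxes of comparable size}
Set $x_k=\re(\ga_k\bar v)/|v|$. Then $x_{k+q}=x_k-|v|$.

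\begin{lem}\label{l:select}
There are a number $s\ge q^{-2}$ and a set $\Gc\subset\Z/q\Z$ of cardinality $N$ such that $s\le s_k<2s$ for $k\in\Gc$, the points $x_k$ with $k\in\Gc$ are at least $s$ apart in $\R/|v|\Z$, and $Ns\ge c|v|/\log q$.
\end{lem}

\begin{proof}
By Lemma \ref{l:LA}, the intervals $[x_k-Cs_k;x_k+Cs_k]$ cover $\R/|v|\Z$. Those with $s_k<|v|/(4Cq)$ cover at most half of this circle. The other values of $s_k$ fall into $O(\log q)$ ranges $[s;2s)$ with $s\ge q^{-2}$. For one of these ranges, the corresponding intervals cover a set of measure at least $c|v|/\log q$. Among the indices in this range, take a maximal subset with the required separation.
\end{proof}

Fix $s$ and $\Gc$, and introduce the parameters
\begin{equation}\label{e:par}
E=\frac{a}{Ns^2},\qquad T=\bigl\lceil\sqrt{mE}\,\bigr\rceil,\qquad R=\frac{1}{\log^2q}\sqrt{\frac NT}.
\end{equation}
Lemmas \ref{l:LA} and \ref{l:select} give
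\begin{equation}\label{e:E}
c\le E\le \frac{CN\log^2q}{W}.
\end{equation}
In particular, $cW/\log^2q\le N\le q$. Using \eqref{e:a}, we obtain for large $q$ that
\begin{equation}\label{e:ranges}
\begin{gathered}
E\le q^{0.11},\qquad q^{1/2}\le T\le q^{0.66},\qquad q+T\le m,\\
R\ge q^{0.1},\qquad Rs\le s\sqrt N\le Cq^{-1/2}.
\end{gathered}
\end{equation}

\subsection{Pairs}
We pair the elements of $\Gc$ as $n$ decreases from $q-1$ to $2$. At level $n$, form as many pairs as possible among the still unpaired elements of $\Gc$ in each level $n$ class. After this step, each level $n$ class contains at most one unpaired element. In the end, at most $2d$ elements remain unpaired. If $k$ and $k'$ are paired at level $n$, then they merge at level $n$, and we set $n_k=n_{k'}=n$.

\begin{dfn}
An address $(k,n)$ is \emph{active} if $k$ belongs to a pair and $n>n_k$. An active address is \emph{branching} if two elements of $\Gc\cap[k]_n$ merge at level $n$. The \emph{leader} of a pair is the member $k$ whose class $[k]_{n_k+1}\subset\Z/q\Z$ has fewer elements, with ties broken arbitrarily.
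\end{dfn}

\begin{lem}\label{l:pairs}
The pairing has the following properties.
\begin{enumerate}
\item Distinct active addresses of the same level have distinct classes. Hence the boxes with active addresses are pairwise disjoint.
\item The boxes $B(k,n_k)$ can be divided into $d+1$ families of pairwise disjoint boxes.
\item There are at most $N$ branching addresses.
\item The sum of $\#[k]_{n_k+1}$ over all leaders $k$ is at most $q\log_2q$.
\end{enumerate}
\end{lem}

\begin{proof}
Claim (1) follows from the construction and Lemma \ref{l:box}. By Lemma \ref{l:conn}(2), a level $n$ class contains at most $d+1$ elements with $n_k=n$, which gives (2). Each branching address of level $n$ adds at least one to the number of classes meeting $\Gc$, as we pass from level $n$ to level $n+1$. This number never exceeds $N$, which gives (3).

For a leader $k$, the class $[k]_{n_k}$ is at least twice as large as $[k]_{n_k+1}$. By (1), a given $j\in\Z/q\Z$ lies in $[k]_{n_k+1}$ for at most one leader of each level. It therefore does so for at most $\log_2q$ leaders in total. Summing over $j$ gives (4).
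\end{proof}

\subsection{Side branches}
Suppose that a point $\xi\in\Tb$ has a lift whose $\Psi$-image lies in some box. Translation by $L$ multiplies $g\circ\Psi$ by $d$. Hence, for each $n$, exactly one lift $\ze$ of $\xi$ to the cylinder satisfies $\frac34d^{-n}<g(\Psi(\ze))<\frac54d^{-n}$. Denote $\Psi(\ze)$ by $z_n(\xi)$. Then $f(z_{n+1}(\xi))=z_n(\xi)$. In particular, the preimage of a box in the cylinder projects to $\Tb$ injectively. Define
$$
S(k,n)=\{\xi\in\Tb\mid z_n(\xi)\in B(k,n),\ z_{n+1}(\xi)\notin B(k,n+1)\}.
$$
This set records the backward orbits that leave the boxes of index $k$ exactly at level $n$.

\begin{lem}\label{l:budget}
The sets $S(k,n)$, taken over all active non-branching addresses, are pairwise disjoint. Hence their total area is at most $2\pi a$.
\end{lem}

\begin{proof}
Let $\xi\in S(k,n)\cap S(l,n')$, where $n\le n'$. Then $z_n(\xi)$ lies in $B(k,n)\cap B(l,n)$, so $k\sim_nl$. If $n=n'$, then $k=l$ by Lemma \ref{l:pairs}(1).

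Suppose that $n<n'$. Then $z_{n+1}(\xi)\in B(l,n+1)$, and $k\sim_{n+1}l$ because $(k,n)$ is not branching. Hence the external argument of $z_{n+1}(\xi)$ is within $3d^{-n-1}$ of $\ta_{k-n-1}$. But $z_{n+1}(\xi)$ lies in a component of $f^{-1}(B(k,n))$ other than $B(k,n+1)$. Its argument is therefore within $d^{-n-1}$ of $\ta_{k-n-1}+j/d$ for some $0<j<d$. This forces $d^n\le 4$, whereas $n\ge 3$.
\end{proof}

\section{Geometric estimates}
\label{s:geom}
We want to pull back a disk about $z(k,n_k)$ that is roughly $R$ times larger than the box. The obstacles lie in the sets
$$
P_j=f(\Crit)\cup\dots\cup f^j(\Crit),\qquad \#P_j\le dj.
$$
They are of two kinds. We show that each kind affects only a small proportion of the pairs.

\subsection{Crowded boxes}

\begin{dfn}
An address $(k,n)$ is \emph{$(j,\rho)$-crowded} if the disk of radius $4\rho\,b(k,n)$ about $z(k,n)$ contains two points of $P_j$ that are at least $\rho\,b(k,n)$ apart.
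\end{dfn}

\begin{lem}\label{l:crowded}
Let $\rho\ge 1$. In a family of pairwise disjoint boxes, at most $C\rho^2j$ have $(j,\rho)$-crowded addresses.
\end{lem}

\begin{proof}
List $P_j$ as $w_1,w_2,\dots$, choosing each $w_i$ as far as possible from the set of its predecessors. Let $r_i$ be this distance, with $r_1=\infty$. The sequence $r_i$ is non-increasing. For any $t>0$, every point of $P_j$ is at a distance less than $t/3$ from some $w_i$ with $r_i\ge t/3$.

Consider a crowded box with center $z$ and size $b$, and put $t=\rho b$. Then $D(z,5t)$ contains two distinct points $w_i$ with $r_i\ge t/3$. The later of the two satisfies $r_i\le 10t$; assign the box to it. Every box assigned to $w_i$ contains a disk of radius $r_i/(160\rho)$ centered in $D(w_i,15r_i)$. By disjointness, at most $C\rho^2$ boxes are assigned to $w_i$.
\end{proof}

\begin{lem}\label{l:pull}
Suppose that $(k,n)$ is not $(j,\rho)$-crowded, and that
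$$
\dist(z(k,n+i),\Crit)\ge 64d\rho\,b(k,n+i)\quad\text{for}\quad 1\le i\le j.
$$
Then the branch of $f^{-j}$ taking $z(k,n)$ to $z(k,n+j)$ is defined on the disk of radius $\rho\,b(k,n)$ about $z(k,n)$.
\end{lem}

\begin{proof}
Write $z_i=z(k,n+i)$ and $b_i=b(k,n+i)$. If $\de=\dist(z_i,\Crit)$, then $|f''/f'|\le 2d/\de$ on $D(z_i,\de/2)$, and so $f$ is univalent on $D(z_i,\de/2d)$. By the Koebe one-quarter theorem, the branch of $f^{-1}$ taking $z_{i-1}$ to $z_i$ is defined on $D(z_{i-1},8\rho b_{i-1})$.

Let $t_i\le 4\rho b_0$ be the largest radius such that the branch of $f^{-i}$ taking $z_0$ to $z_i$ is defined on $D(z_0,t_i)$. If $t_i<4\rho b_0$, then the boundary of this disk meets $P_j$. Assume that $t_j<\rho b_0$, and let $i$ be the first index with $t_i<4\rho b_0$. Since $(k,n)$ is not crowded, $t_i<2\rho b_0$. On the other hand, the branch of $f^{-(i-1)}$ is univalent on $D(z_0,4\rho b_0)$, so it maps $D(z_0,2\rho b_0)$ into $D(z_{i-1},8\rho b_{i-1})$. Hence $t_i\ge 2\rho b_0$, a contradiction.
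\end{proof}

\subsection{Boxes near critical points}
Call an active address $(k,n)$ \emph{critical} if $n\le m$ and $\dist(z(k,n),\Crit)<128dR\,b(k,n)$. Disjointness bounds the number of critical addresses at each scale around a critical point, but there may be many scales. To deal with this, we use the return time argument of Przytycki \cite{Prz93}; compare its use in \cite{LPS16}.

\begin{lem}\label{l:return}
If $\om\in\Crit$ and $D(\om,e^{-T})\not\subset K$, then this disk contains at most $Cm/T$ points of $P_m$.
\end{lem}

\begin{proof}
Let $D'=D(\om,2e^{-T})$. We have $\diam f(D')\le Ce^{-2T}$, and every forward image of $D'$ meets $K$. Hence $\diam f^j(D')\le C^je^{-2T}<e^{-T}$ for $1\le j\le cT$. If a point of $D(\om,e^{-T})$ returned to that disk after such a number $j$ of steps, we would have $f^j(D')\subset D'$ and so $D'\subset K$. Thus consecutive visits of each critical orbit are at least $cT$ steps apart. It remains to recall that $T\le m$.
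\end{proof}

Call a paired element $k$ \emph{plain} if at most $20$ addresses $(k,n)$ are branching. By Lemma \ref{l:pairs}(3), at most $N/20$ paired elements are not plain.

\begin{prop}\label{p:critical}
At most $CN/\log q$ plain elements $k$ have a critical address $(k,n)$.
\end{prop}

\begin{proof}
For each such $k$, choose one critical address $(k,n)$. Write $z=z(k,n)$ and $b=b(k,n)$. Let $\om$ be a critical point nearest to $z$, and put $\de=|z-\om|$. Then $b/16\le\de\le 128dRb$. Call $t=\lfloor\log(1/\de)\rfloor$ the \emph{scale} of $k$; clearly, $t\ge -C$. By Lemma \ref{l:pairs}(1), at most $CR^2$ elements share the same $\om$ and $t$. Set
$$
\Delta=E\log^3q,\qquad A=\{w\mid \de e^{-\Delta}<|w-\om|<\de e^{\Delta}\}.
$$

If $t>2T$, then $A\subset D(\om,e^{-T})$ by \eqref{e:ranges}, and Lemma \ref{l:return} applies because $z\notin K$. Hence the elements for which $t\le 2T$ or $A\cap P_m\ne\varnothing$ occupy at most $C(T+m\Delta/T)$ scales. By \eqref{e:par}, their number is at most
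$$
CR^2(T+m\Delta/T)\le CR^2T\log^3q=CN/\log q.
$$

Now suppose that $t>2T$ and $A\cap P_m=\varnothing$. Put $J=\lceil E\log q\rceil$. We claim that
\begin{equation}\label{e:wrap}
\area S(k,\ell)\ge cJs^2
\end{equation}
for some active non-branching address $(k,\ell)$. By Lemma \ref{l:budget}, this can happen for at most $Ca/(Js^2)\le CN/\log q$ elements, so the claim implies the proposition.

The map $u\mapsto\om+(z-\om)e^u$ covers $A$ by the strip $|\re u|<\Delta$. For $n\le\ell\le m$, let $\phi_\ell$ be its lift under $f^{\ell-n}$ with $\phi_\ell(0)=z(k,\ell)$. The function $\phi_m$ is bounded by $C$ and has no critical points. By Lemmas \ref{l:m} and \ref{l:select},
$$
|\phi_m'(0)|=\frac\de b\,s_k\,|\Psi'(\ze(k,m))|\ge q^{-7}.
$$
Thus $\log(C/|\phi_m'|)$ is a positive harmonic function on $D(0,\Delta-1)$, and its value at $0$ is at most $C\log q$. The Harnack inequality gives $|\phi_m''/\phi_m'|\le C\Delta^{-1}\log q$ on $D(0,\Delta/2)$. Consequently, $\phi_m'/\phi_m'(0)=1+O(1/\log q)$ on $D(0,8J)$, and $\phi_m$ is univalent there.

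The image of $D(0,8J)$ lies within $CJRs\,|\Psi'(\ze(k,m))|$ of $z(k,m)$. The factor $JRs$ is small by \eqref{e:ranges}. By Lemma \ref{l:m}, we can write $\phi_m=\Psi\circ\chi$ on $D(0,8J)$, where $\chi$ maps this disk univalently into $D(\ze(k,m),1)$ and $|\chi'|\asymp s\de/b$. Let $Q\subset D(0,1)$ be the lift of $D(z,b/32)$ to the strip that contains $0$. Its area is comparable to $(b/\de)^2$. Hence the sets $\chi(Q+2\pi ij)$, where $1\le j\le J$, are pairwise disjoint and have area at least $cs^2$ each. Their union projects to $\Tb$ injectively, since $f^{m-n}\circ\Psi$ maps it into $B(k,n)$.

It remains to locate these projections. Consider the subgroups
$$
H_\ell=\{j\in\Z\mid \phi_\ell(u+2\pi ij)\equiv\phi_\ell(u)\},\qquad \Z=H_n\supset\dots\supset H_m.
$$
For $j\in H_\ell$, the map $u\mapsto\phi_{\ell+1}(u+2\pi ij)$ is one of the $d$ lifts of $\phi_\ell$ under $f$, and distinct lifts differ at every point. It follows that $[H_\ell:H_{\ell+1}]\le d$. Also, $\phi_\ell(Q)\subset B(k,\ell)$ for all $\ell$, and $f$ is injective on $B(k,\ell+1)$. Therefore $\chi(Q+2\pi ij)$ projects into $S(k,\ell)$ whenever $j\in H_\ell\sm H_{\ell+1}$ and $1\le j\le J$.

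By univalence, $H_m$ contains none of $1,\dots,J$, and $J>d^{20}$ for large $q$. Since $k$ is plain, $H_{\ell+1}\ne H_\ell$ for some non-branching $(k,\ell)$. For the first such $\ell$, the index of $H_\ell$ in $\Z$ is at most $d^{20}$. Then $H_\ell\sm H_{\ell+1}$ contains at least $cJ$ of the numbers $1,\dots,J$, and \eqref{e:wrap} follows.
\end{proof}

\subsection{Local symmetries}
We now turn mergers into conformal maps of the cylinder that preserve $\Psi$. Set $M=20N^{-1}q\log_2q$.

\begin{prop}\label{p:sym}
There are a radius $r=cRs$ and a set $\Hc$ of at least $N/4$ leaders with the following property. For each $k\in\Hc$, we have $\#[k]_{n_k+1}\le M$, and there is a univalent map $\tau_k$ from $D(\ze(k,n_k),2r)$ to the cylinder such that, at every point $\ze$ of this disk,
$$
|\tau_k'(\ze)|\asymp 1,\qquad \Psi(\tau_k(\ze))=\Psi(\ze),\qquad \Psi(\tau_k(\ze)-L)\ne\Psi(\ze-L).
$$
\end{prop}

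\begin{proof}
Discard a pair if one of its members $k$ satisfies any of the following conditions:
\begin{enumerate}
\item $k$ is not plain, or $k$ is a leader with $\#[k]_{n_k+1}>M$;
\item $k$ is plain and has a critical address;
\item $(k,n_k)$ is $(T,R)$-crowded;
\item $(k,n_k+i)$ is $(m,2R)$-crowded for all $1\le i\le T$.
\end{enumerate}
By Lemma \ref{l:pairs}, condition (1) removes at most $N/10$ pairs. Condition (2) removes at most $CN/\log q$ pairs, by Proposition \ref{p:critical}. By Lemmas \ref{l:pairs} and \ref{l:crowded}, conditions (3) and (4) remove at most $CR^2T$ and $CR^2m/T$ pairs, respectively. Both numbers are $O(N/\log^4q)$. We started with at least $N/2-d$ pairs, so at least $N/4$ remain. Let $\Hc$ be the set of their leaders.

Let $k$ be either member of a remaining pair. Write $n=n_k$, $z=z(k,n)$ and $b=b(k,n)$. Choose $i\in[1;T]$ such that $(k,n+i)$ is not $(m,2R)$-crowded. By Lemma \ref{l:pull} with $\rho=R$, the disk $D(z,Rb)$ pulls back univalently to level $n+i$. The pullback of $D(z,Rb/2)$ lies within $2R\,b(k,n+i)$ of $z(k,n+i)$. By the same lemma with $\rho=2R$, it pulls back further to level $m$. There, the pullback of $D(z,Rb/4)$ lies within $Rs_k|\Psi'(\ze(k,m))|$ of $z(k,m)$. Since $Rs$ is small, Lemma \ref{l:m} lets us lift it under $\Psi$. Translating by $(m-n)L$, we obtain an inverse branch $\varphi_k$ of $\Psi$ on $D(z,Rb/4)$ with
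$$
\varphi_k(z)=\ze(k,n),\qquad |\varphi_k'(z)|=s_k/b.
$$

Now let $k$ be the leader and $k'$ its partner. Since $R$ is large, Lemma \ref{l:box} and the Koebe theorem show that $\varphi_k$ and $\varphi_{k'}$ are both defined on a disk $D'=D(z,cRb)$, with derivatives comparable to $s/b$. This disk contains the equipotential arc from $z$ to $z(k',n)$ over their connector. Moreover, $\varphi_k(D')$ contains $D(\ze(k,n),2r)$ for a suitable $r=cRs$. On the latter disk, set $\tau_k=\varphi_{k'}\circ\Psi$. This map is univalent and has the first two properties.

For the third, note that $\Psi(\varphi_k-L)$ and $\Psi(\varphi_{k'}-L)$ are branches of $f^{-1}$ on $D'$, so they either coincide or differ everywhere. If they coincided, they would lift the above arc to an equally oriented equipotential arc from $z(k,n+1)$ to $z(k',n+1)$ of angular length less than $1/d$. This contradicts Lemma \ref{l:conn}(3).
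\end{proof}

\subsection{The area estimate}
Many boxes fall into the domains of the maps $\tau_k$, simply because the torus has small area. The next lemma makes this quantitative. Say that $k\in\Hc$ \emph{reaches} an address $(l,n)$ if $l\in\Hc$, $n\ge n_l$, and the distance from $\ze(k,n_k)$ to $\ze(l,n)$ in the cylinder is less than $r$.

\begin{lem}\label{l:reach}
At least $cN^2Rs^2/(aM)$ addresses are reached.
\end{lem}

\begin{proof}
Let $X$ be the number of triples $(k,l,j)\in\Hc\times\Hc\times\Z$ such that $\ze(k,0)$ and $\ze(l,j)$ are less than $r$ apart. For $\xi\in\Tb$, let $\nu(\xi)$ count the lifts of $\xi$ in the disks $D(\ze(k,0),r/2)$, summed over $k\in\Hc$. Since $r<1$, we have
$$
\int_\Tb\nu=\frac{\pi r^2}{4}\,\#\Hc,\qquad \int_\Tb\nu^2\le\frac{\pi r^2}{4}\,X.
$$
The Cauchy--Schwarz inequality gives $X\ge cN^2r^2/a$. The set of triples is invariant under $(k,l,j)\mapsto(l,k,-j)$, so at least half of them satisfy $n_k+j\ge n_l$. For each of these, $k$ reaches $(l,n_k+j)$.

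It now suffices to show that a given address is reached by at most $CMR$ elements $k$. By Lemma \ref{l:conn}(3), the angle $\ta_{k-n_k-1}$ lies in a level $n_k+1$ connector adjacent to a major hole. This connector contains at most $M$ points of $\Theta$. Hence $k-n_k$ takes at most $2dM$ values modulo $q$.

Fix an integer $e$ representing one of these values, and represent the corresponding elements by the integers $k=n_k+e$. They lie in an interval of length $q$. By Lemma \ref{l:LA}, the points $\ga_k+eL\in\C$, which represent $\ze(k,n_k)$, lie in a set of diameter at most $C$. Those that project to a given disk of radius $r$ in the cylinder therefore lie in at most $C$ disks of radius $r$ in $\C$. The numbers $x_k$ are at least $s$ apart, so each such disk contains at most $Cr/s\le CR$ of the points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Lemma \ref{l:pairs}(3), at most $2N$ of the reached addresses $(l,n)$ have $n=n_l$ or are branching. Consider any other address $(l,n)$, reached by some $k$. It is active and non-branching. Since $s\le r$, the set $\beta(l,n)$ lies in the domain of $\tau_k$. For $\ze\in\beta(l,n)$, the points $\Psi(\tau_k(\ze)-L)$ and $\Psi(\ze-L)$ are distinct $f$-preimages of $\Psi(\ze)\in B(l,n)$. The second lies in $B(l,n+1)$, so the first does not. Thus $\tau_k(\beta(l,n))$ projects injectively into $S(l,n)$, and $\area S(l,n)\ge cs^2$.

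By Lemma \ref{l:budget}, the number of reached addresses is at most $2N+Ca/s^2\le Ca/s^2$. Comparing with Lemma \ref{l:reach}, we obtain $N^2Rs^4\le Ca^2M$, that is,
$$
NR\le CE^2q\log q.
$$
By \eqref{e:par}, we have $R\ge cN^{1/2}(mE)^{-1/4}\log^{-2}q$. Therefore
$$
N^{3/2}\le CE^{9/4}m^{1/4}q\log^3q.
$$
Now use \eqref{e:E}, together with $N\le q$ and $m\le Ca^{-1}\log q$. This gives
$$
W^{9/4}\le Cq^{7/4}a^{-1/4}(\log q)^{31/4}.
$$
Since $W=|v|^2/a$ and $a\le|v|/q$, it follows that
$$
|v|^{9/2}\le Cq^{7/4}a^2(\log q)^{31/4}\le Cq^{-1/4}|v|^2(\log q)^{31/4}.
$$
Hence $|v|\le Cq^{-1/10}(\log q)^{31/10}$. As $L-2\pi ip/q=v/q$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:limb}]
If $z^2+\mu$ has a fixed point of multiplier $\la$, then $\mu=\la/2-\la^2/4$. The root of $\Lc_{p/q}$ corresponds to $\la=e^{2\pi ip/q}$. By Theorem \ref{t:main} with $d=2$, every other point of the limb lies within $Cq^{-11/10}\log^4q$ of the root. There are fewer than $q$ limbs with denominator $q$, so the series converges when $11t/10>2$.
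\end{proof}

\begin{thebibliography}{BOT26}

\bibitem[BOT26]{BOT26}
A.~Blokh, L.~Oversteegen, V.~Timorin,
\emph{Renormalization, equipotential annuli and the Hausdorff measure},
arXiv:2606.20188.

\bibitem[DL23]{DL23}
D.~Dudko, M.~Lyubich,
\emph{Local connectivity of the Mandelbrot set at some satellite parameters of bounded type},
Geom. Funct. Anal. \textbf{33} (2023).

\bibitem[DLS20]{DLS20}
D.~Dudko, M.~Lyubich, N.~Selinger,
\emph{Pacman renormalization and self-similarity of the Mandelbrot set near Siegel parameters},
J. Amer. Math. Soc. \textbf{33} (2020).

\bibitem[EL89]{EL89}
A.~Eremenko, G.~Levin,
\emph{Periodic points of polynomials},
Ukrainian Math. J. \textbf{41} (1989).

\bibitem[Gol92]{Gol92}
L.~Goldberg,
\emph{Fixed points of polynomial maps. I. Rotation subsets of the circles},
Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{25} (1992).

\bibitem[Hub93]{Hub93}
J.~H.~Hubbard,
\emph{Local connectivity of Julia sets and bifurcation loci: three theorems of J.-C.~Yoccoz},
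in: Topological Methods in Modern Mathematics, Publish or Perish, 1993.

\bibitem[Kap21]{Kap21}
A.~Kapiamba,
\emph{An optimal Yoccoz inequality for near-parabolic quadratic polynomials},
arXiv:2103.03211.

\bibitem[Lev91]{Lev91}
G.~Levin,
\emph{On Pommerenke's inequality for the eigenvalues of fixed points},
Colloq. Math. \textbf{62} (1991).

\bibitem[Lev09]{Lev09}
G.~Levin,
\emph{Multipliers of periodic orbits of quadratic polynomials and the parameter plane},
Israel J. Math. \textbf{170} (2009).

\bibitem[LPS16]{LPS16}
G.~Levin, F.~Przytycki, W.~Shen,
\emph{The Lyapunov exponent of holomorphic maps},
Invent. Math. \textbf{205} (2016).

\bibitem[Mil92]{Mil92}
J.~Milnor,
\emph{Problems on local connectivity},
in: Problems in Holomorphic Dynamics (B.~Bielefeld, M.~Lyubich, eds.), Stony Brook IMS preprint, 1992.

\bibitem[Mil06]{Mil06}
J.~Milnor,
\emph{Dynamics in One Complex Variable}, 3rd ed.,
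Princeton University Press, 2006.

\bibitem[Pet93]{Pet93}
C.~L.~Petersen,
\emph{On the Pommerenke--Levin--Yoccoz inequality},
Ergodic Theory Dynam. Systems \textbf{13} (1993).

\bibitem[Pom86]{Pom86}
Ch.~Pommerenke,
\emph{On conformal mapping and iteration of rational functions},
Complex Variables Theory Appl. \textbf{5} (1986).

\bibitem[Prz93]{Prz93}
F.~Przytycki,
\emph{Lyapunov characteristic exponents are nonnegative},
Proc. Amer. Math. Soc. \textbf{119} (1993).

\end{thebibliography}

\end{document}
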